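\documentclass[10pt,reqno]{article}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\ep}{\epsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ycal}{\mathcal{Y}}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\pf}{\medskip\noindent{\sl Proof}. \ }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\numberwithin{equation}{section}

\begin{document}

\title{Characterization of the gradient blow-up for adjacent convex inclusions of arbitrary shape and conductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
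\maketitle

\begin{abstract}
We consider two nearly touching smooth convex inclusions in $\RR^n$, $n\ge2$, with arbitrary constant conductivities. In two dimensions we show that the potential is a multiple of an explicit Lerch-type function plus a remainder whose gradient is bounded independently of the distance and the conductivities. This was known for disks. In every dimension we obtain optimal estimates for derivatives of all orders, which were known for disks and for balls in $\RR^3$. For $n\ge3$ we also identify the leading term of the gradient through an equation for the half-Laplacian. The main tool is a regularity estimate across the gap which is uniform in both conductivities.
\end{abstract}

\section{Introduction}
We study the electric field between two close inclusions of general shape in $\RR^n$, $n\ge2$. Write $x=(x_1,x')$ and $d=n-1$. Let $D_1^0\subset\{x_1<0\}$ and $D_2^0\subset\{x_1>0\}$ be bounded convex domains with $C^\infty$ boundaries which touch at the origin. We assume that the gap between them has width $a(x')+O(|x'|^3)$, where $a$ is a positive definite quadratic form. For $0<\ep\le1$ put
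$$D_j=D_j^0+(-1)^j\tfrac{\ep}{2}e_1,\qquad \Gamma_j=\p D_j,\qquad \Om=\RR^n\setminus\overline{D_1\cup D_2}.$$
Let $\sigma=k_j\in(0,\infty)$ in $D_j$ and $\sigma=1$ in $\Om$. Given an entire harmonic function $H$, let $u$ solve
\beq\label{eq}
\begin{cases}
\nabla\cdot\sigma\nabla u=0&\mbox{in }\RR^n,\\
u-H=O(|x|^{1-n})&\mbox{as }|x|\to\infty.
\end{cases}
\eeq
The problem is to describe $\nabla u$ when $\ep$, $k_1$ and $k_2$ vary independently.

For fixed conductivities, $\nabla u$ is bounded independently of $\ep$ by the results of Li and Vogelius \cite{LV} and Li and Nirenberg \cite{LN}. For perfect conductors the blow-up rate is $\ep^{-1/2}$ if $n=2$, $|\ep\log\ep|^{-1}$ if $n=3$, and $\ep^{-1}$ if $n\ge4$ \cite{AKL,Y,BLY}, and the singular term is described in \cite{KLY,ACKLY,KLeeY,LLY}. For perfect insulators and $n\ge3$, Dong, Li and Yang \cite{DLY,DLY2} found the rate, and Li and Zhao \cite{LZ} proved the endpoint estimate for general shapes. The survey \cite{DY2} notes that an asymptotic formula is missing in that case.

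To our knowledge, sharp results which are uniform in the conductivities are available only for round inclusions. For disks, optimal gradient bounds were proved in \cite{AKL,AKLLL}, and Lim and Yu \cite{LY} expressed the singular term through the Lerch transcendent, with a remainder of bounded gradient. Higher derivatives were estimated by Dong and Li \cite{DL}, Ji and Kang \cite{JK}, and Dong and Yang \cite{DY}. Recently Gong and Li \cite{GL} obtained sharp bounds of all orders for two balls in $\RR^3$. These works rely on inversions or on separation of variables. Kang \cite{Kang} asked about general shapes and higher dimensions when $k_1<1<k_2$; the limiting case $k_1=0$, $k_2=\infty$ is treated in \cite{DY}.

The purpose of this paper is to remove the restrictions on the shape and the dimension. To state the results, set
$$\tau_j=\frac{k_j-1}{k_j+1},\qquad\tau=\tau_1\tau_2,\qquad \ell=\sqrt\ep+1-\tau,\qquad\rho(x)=\ell+|x|.$$
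We have
\beq\label{tau}
1-\tau=\frac{2(k_1+k_2)}{(1+k_1)(1+k_2)}=\frac{2(k_1^{-1}+k_2^{-1})}{(1+k_1^{-1})(1+k_2^{-1})},
\eeq
and $\ell$ is small only if the conductivities are both large or both small. Fix a ball $B_{R_*}$ centered at $0$ which contains $\overline{D_1\cup D_2}$ for all $\ep$. The letters $R_0$ and $\ell_0$ denote small constants determined by the shapes. Constants $C$ may depend on the shapes, on $H$ and on the order of a derivative, but never on $\ep$, $k_1$, $k_2$.

Let $\Om^0=\RR^n\setminus\overline{D_1^0\cup D_2^0}$. Let $u^0$ and $v^0$ be the harmonic functions in $\Om^0$ which are bounded near $0$, equal $H+O(|x|^{1-n})$ at infinity, and satisfy respectively $u^0=\mbox{const}$ and $\p_\nu v^0=0$ on $\p\Om^0\setminus\{0\}$. Here $\nu$ points out of the inclusions. As in \cite{GN,KLeeY}, define
$$\Fcal(H)=\int_{\p D_2^0}\p_\nu u^0\,dS.$$

For $n=2$ write $z=x_1+ix_2$ and $a=\kappa x_2^2/2$, so that $\kappa$ is the sum of the curvatures at the contact point. Let $\Hcal=H+i\tilde H$ be holomorphic, and put
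$$r_*=\sqrt{2/\kappa},\qquad p=r_*\sqrt\ep,\qquad\beta=\frac{r_*(1-\tau)}{4\sqrt\ep}.$$
With the Lerch-type function $L(\zeta;\beta)=-\int_0^1\zeta t^\beta(1+\zeta t)^{-1}dt$ of \cite{LY}, define
$$q(z)=-L\Big(\frac{p+z}{p-z};\beta\Big),\quad z\in\CC\setminus[p,\infty),\qquad
\Psi(z)=\begin{cases}q(z)-q(-z)&\mbox{in }\Om,\\(1-\tau_1)q(z)&\mbox{in }D_1,\\-(1-\tau_2)q(-z)&\mbox{in }D_2.\end{cases}$$

For $n\ge3$ let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(S^{d-1},a\,dS)$. Following \cite{DLY2}, let $\lambda_1$ be the first nonzero eigenvalue of $\mathcal A=-a^{-1}\mathrm{div}_S(a\nabla_S)$, and define $\alpha>0$ by $\alpha(\alpha+d)=\lambda_1$. Testing with the coordinate functions gives $\lambda_1\le d-1$, so $\alpha<1$. Let $\Ycal$ be the eigenspace of $\lambda_1$ and $\Pi$ the orthogonal projection onto it. Put
$$\Bcal(H)=\lim_{r\to0}r^{-\alpha}\,\Pi\,[v^0(0,r\,\cdot)]\in\Ycal,\qquad
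\theta=\begin{cases}1/\log(2+1/\ell),&n=3,\\1,&n\ge4.\end{cases}$$

The following three theorems are our main results.

\begin{theorem}\label{thm1}
Let $n=2$ and $\ell\le\ell_0$. There is a number $c$ with $|c|\le C$, real if $k_1,k_2>1$ and purely imaginary if $k_1,k_2<1$, such that
$$u=\Re\{c\Psi\}+u_b\quad\mbox{in }B_{R_0},\qquad|\nabla u_b|\le C\quad\mbox{in each of }\Om,\ D_1,\ D_2.$$
Outside $B_{R_0}$ we have $|\nabla(u-H)|\le C$. The number $c$ is given by \eqref{c}. As $\ell\to0$, it tends to $\Fcal(H)/2\pi$ in the first case and to $i\Fcal(\tilde H)/2\pi$ in the second.
\end{theorem}
\pf Combine Propositions \ref{prop:2d} and \ref{prop:c} with Lemma \ref{lem:basic} and Proposition \ref{prop:easy}.\qed

\begin{theorem}\label{thm2}
Let $n\ge2$, $m\ge1$, and
$$W_m=\begin{cases}1&\mbox{if }(k_1-1)(k_2-1)\le0,\\
\rho^{-m}&\mbox{if }(k_1-1)(k_2-1)>0,\ n=2,\\
1+\theta\rho^{-m-1}&\mbox{if }k_1,k_2>1,\ n\ge3,\\
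\rho^{\alpha-m}&\mbox{if }k_1,k_2<1,\ n\ge3.\end{cases}$$
Then $|\nabla^mu|\le CW_m$ in $B_{R_*}\setminus(\Gamma_1\cup\Gamma_2)$, and $(1+k_j)|\nabla^mu|\le CW_m(0)$ in $D_j$.
\end{theorem}
\pf See Propositions \ref{prop:easy}, \ref{prop:high} and \ref{prop:low}.\qed

\begin{theorem}\label{thm3}
Let $n\ge3$, and let the parameters vary so that $\ell\to0$ and $\sqrt\ep/\ell\to t\in[0,1]$. The following expansions hold uniformly in $B_{R_0}$.

\noindent{\rm(i)} If $k_1,k_2>1$, then
$$\nabla u(x)=\frac{\theta}{\ell^2}\Big(\frac{\Fcal(H)}{\mathcal C}P_t(x'/\ell)\,e_1+o(1)\Big)\quad\mbox{in }\Om.$$
Here $\mathcal C>0$ is the geometric constant \eqref{C}, and $P_t$ is the unique smooth solution of
\beq\label{P}
(t^2+a)P+\tfrac{1-t}2(-\Delta)^{-1/2}P=1\quad\mbox{in }\RR^d,\qquad P(y')=O(|y'|^{-2}).
\eeq

\noindent{\rm(ii)} If $k_1,k_2<1$, then
$$\nabla u(x)=\ell^{\alpha-1}\begin{cases}\big(0,\nabla_{y'}V(x'/\ell)\big)+o(1)&\mbox{in }\Om,\\ \nabla V(x/\ell)+o(1)&\mbox{in }D_1\cup D_2.\end{cases}$$
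Here $V$ is the smooth solution, unique up to an additive constant, of
\beq\label{V}
\begin{cases}
\nabla\cdot\big((t^2+a)\nabla V\big)=\frac{1-t}2(-\Delta)^{1/2}V&\mbox{in }\RR^d,\\
V(y')-|y'|^\alpha\Bcal(H)(y'/|y'|)\to\mbox{\rm const}&\mbox{as }|y'|\to\infty,
\end{cases}
\eeq
extended to the half-spaces $\pm y_1>0$ by the Poisson integral.
\end{theorem}
\pf This is proved in sections \ref{sub:highprofile} and \ref{sub:lowprofile}.\qed

\begin{cor}\label{cor}
For every pair of shapes, $\Fcal(x_1)>0$, and for $n\ge3$ the map $\Bcal$ takes the harmonic polynomials onto $\Ycal$. Whenever the relevant factor $\Fcal(H)$, $\Fcal(\tilde H)$ or $\Bcal(H)$ is nonzero,
$$\sup_{\Om\cap B_{R_0}}|\nabla^mu|\ge W_m(0)/C\quad\mbox{for all sufficiently small }\ell.$$
Thus all the rates in Theorem \ref{thm2} are optimal.
\end{cor}
\pf The first two claims are Lemmas \ref{lem:touch} and \ref{lem:onto}. Suppose that the lower bound fails along a sequence with $\ell\to0$. By Theorem \ref{thm2}, a subsequence of $\nabla u(0,\ell y')/W_1(0)$ converges locally smoothly to a polynomial in $y'$ which tends to $0$ at infinity, hence to $0$. This contradicts Theorem \ref{thm3} if $n\ge3$, and Theorem \ref{thm1} with \eqref{q0} if $n=2$.\qed

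For disks, \eqref{c} gives $c=r_*^2\p_1H(0)$ or $c=-ir_*^2\p_2H(0)$, the coefficients found in \cite{LY}. The first case of Theorem \ref{thm2} answers Kang's question for \eqref{eq}. For balls in $\RR^3$ we have $\alpha=\sqrt2-1$, and the upper bounds agree with those of \cite{GL}. For fixed $\ep$, the function $u$ converges to the insulated solution as $k_1,k_2\to0$, so the case $t=1$ of Theorem \ref{thm3}(ii) also gives the leading term for perfect insulators. An integral equation of the type \eqref{P} was derived formally for spheres by Batchelor and O'Brien \cite{BO}.

We note what is not proved here. For $n\ge3$ the remainder is shown to be of lower order, not to be bounded. For $n=2$ and general shapes, $c$ depends on the parameters, and we give no rate for its convergence. Unlike \cite{DL,DY,GL}, we do not treat source terms.

The paper is organized as follows. Section 2 contains the regularity lemma on which everything else rests. In section 3 we expand $u$ in two dimensions, and in section 4 we treat $n\ge3$. Section 5 concerns bounded domains.

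\section{Preliminary}
\subsection{Basic estimates}
For $|x'|\le2R_0$ the facing part of $\Gamma_j$ is a graph $x_1=(-1)^jf_j(x')$, and
$$\delta:=f_1+f_2=\ep+a(x')+O(|x'|^3),\qquad|\nabla f_j|\le C|x'|.$$
We call $\{|x'|\le R_0,\ -f_1\le x_1\le f_2\}$ the neck, and write $\nabla'=\nabla_{x'}$. The restrictions of $u$ to $\Om$ and to the inclusions are denoted by $u^+$ and $u^-$. They are smooth up to $\Gamma_j$, where $u^+=u^-$ and $\p_\nu u^+=k_j\p_\nu u^-$. Derivatives of $u$ are always taken in each phase separately.

\begin{lemma}\label{lem:basic}
For each fixed $R$ we have $\int_{B_R}\sigma|\nabla u|^2+\osc_{B_R}u\le C$. Moreover, $|\nabla^m(u-H)|\le C|x|^{1-n-m}$ for $|x|\ge2R_*$ and $m\ge0$.
\end{lemma}
\pf Let $\chi$ be smooth, equal to $0$ on $B_{R_*}$ and to $1$ outside $B_{3R_*/2}$. The function $v=u-\chi H$ solves $\nabla\cdot\sigma\nabla v=-\Delta(\chi H)$. The right-hand side has mean zero and is supported in an annulus where $\sigma=1$. Testing with $v$ and using Poincar\'e's inequality on the annulus, we get $\int\sigma|\nabla v|^2\le C$. The rest follows from the expansion of $u-H$ in spherical harmonics outside $B_{3R_*/2}$ and from the maximum principle.\qed

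We recall some standard estimates for a harmonic function $v$ in the fixed smooth domain $D_j$. Let $\rho=\rho(x)$ and let $\nabla_\Gamma$ be the tangential gradient. Schauder estimates for the Dirichlet problem give
\beq\label{dir}
\rho^m|\nabla^mv(x)|\le C\osc_{D_j\cap B_{\rho/8}(x)}v+C\sum_{i=1}^{m+1}\rho^i\sup_{\Gamma_j\cap B_{\rho/8}(x)}|\nabla_\Gamma^iv|.
\eeq
The Neumann function of $D_j$ is $O(|x-y|^{2-n})$ if $n\ge3$, and its gradient is $O(|x-y|^{1-n})$ for all $n$. Let $\bar v$ be the mean of $v$ on $\Gamma_j$, and put
$$T(x)=\sup_{\Gamma_j\cap B_{\rho/2}(x)}|\p_\nu v|+\int_{\Gamma_j}\frac{|\p_\nu v(y)|\,dS(y)}{(\rho(x)+\rho(y))^{d}}.$$
These bounds and Schauder estimates for the Neumann problem give
\begin{gather}
|v(x)-\bar v|\le C\int_{\Gamma_j}|x-y|^{2-n}|\p_\nu v(y)|\,dS(y)\quad(n\ge3),\label{neu0}\\
\int_{D_j\cap B_{\rho/4}(x)}|\nabla v|^2\le C\rho^nT(x)^2,\label{neu1}\\
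\rho^{m-1}|\nabla^mv(x)|\le CT(x)+C\sum_{i=1}^m\rho^i\sup_{\Gamma_j\cap B_{\rho/4}(x)}|\nabla_\Gamma^i\p_\nu v|.\label{neu2}
\end{gather}

\subsection{A regularity lemma}
The next lemma says that, whatever the conductivities are, solutions are smooth on the scale $\rho$, although the width of the gap is only $O(\rho^2)$. The identity in Step 3 of its proof is a higher order version of Reilly's formula \cite{R}.

\begin{lemma}\label{lem:core}
Let $m\ge1$, $0<\mu\le1/2$ and $y\in\overline\Om\cap B_{2R_*}$. If $u$ is any solution of $\nabla\cdot\sigma\nabla u=0$ in $B=B_{\mu\rho(y)}(y)$, then
$$|\nabla^mu^+(y)|^2\le C\rho(y)^{1-n-2m}\int_B\sigma|\nabla u|^2,$$
where $C$ depends only on $m$, $\mu$ and the shapes.
\end{lemma}
\pf Only derivatives of order at most $m+n+1$ will occur. Let $R_1$ be a small constant to be chosen, and suppose first that $|y|+\sqrt\ep\le R_1$. Put
$$r=\min\{\mu\rho(y)/10,R_1\},\qquad Q_s=\{|x_1|<s,\ |x'-y'|<s\}\quad(r/2\le s\le r).$$
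Since $|y|+\sqrt\ep\le10r/\mu$, we have $\delta\le Cr^2$ and $|\nabla f_j|\le Cr$ on $Q_r$, with $C$ independent of $R_1$. In particular $Q_r\subset B$, and the gap lies in $\{|x_1|<r/4\}$.

For each $x'$, let $M_i$ be the maximum of $|\nabla^iu^+|$ on the segment $-f_1\le x_1\le f_2$, and let $I_i$ be the integral of $|\nabla^iu^+|^2$ over it. Let $N_i^2=\sum_jk_j|\nabla^iu^-|^2$, the $j$-th term being evaluated at the endpoint on $\Gamma_j$. Finally, put
$$E_i(s)=\sum_{l=1}^ir^{2l-2}\int_{Q_s}\sigma|\nabla^lu|^2.$$

{\it Step 1.} We claim that
\beq\label{step1}
M_i^2\le C\sum_{l=1}^i\big(r^{-1}N_l^2+r^{-2}I_l+r^2I_{l+1}\big).
\eeq
If $|y'|+\sqrt\ep\ge3r$, then $\delta\ge r^2/C$ on $Q_r$, and the claim follows from the one-dimensional inequality $M_i^2\le2\delta^{-1}I_i+2\delta I_{i+1}$.

Otherwise $1-\tau\ge r$, because $\rho(y)\ge20r$. By \eqref{tau} there are $j,j'\in\{1,2\}$, possibly equal, with $k_j\ge r/4$ and $1/k_{j'}\ge r/4$. Differentiate the identity $u^+=u^-$ on $\Gamma_j$ $i$ times in $x'$, and the identity $\p_\nu u^+=k_{j'}\p_\nu u^-$ on $\Gamma_{j'}$ $i-1$ times. Since $1\le C(k_j/r)^{1/2}$ and $k_{j'}\le C(k_{j'}/r)^{1/2}$, we find that $|\nabla'^iu^+|$ on $\Gamma_j$ and $|\nabla'^{i-1}\p_1u^+|$ on $\Gamma_{j'}$ are both at most
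$$Cr^{-1/2}\sum_{l=1}^iN_l+CrM_i+C\sum_{l=1}^{i-1}M_l.$$
Along the segment, each of these two quantities changes by at most $(\delta I_{i+1})^{1/2}$. By harmonicity, $|\nabla^iu^+|\le C|\nabla'^iu^+|+C|\nabla'^{i-1}\p_1u^+|$. For small $R_1$ we can absorb $CrM_i$, and \eqref{step1} follows by induction on $i$.

{\it Step 2.} Let $\zeta$ be a cutoff function supported in $Q_s$, independent of $x_1$ for $|x_1|<r/4$, with $|\nabla\zeta|\le C/r$. For any smooth $V$ and $\eta>0$, integration of $\p_1(\zeta^2|V|^2)$ over $D_j$ gives
$$r^{-1}\int_{\Gamma_j}\zeta^2|V|^2dx'\le\eta\int_{D_j}\zeta^2|\nabla V|^2+C_\eta r^{-2}\int_{D_j\cap Q_s}|V|^2.$$
Together with \eqref{step1} this shows that, if $R_1$ is small in terms of $\eta$,
\beq\label{step2}
\int\zeta^2(M_i^2+N_i^2)\,dx'\le\eta\int\sigma\zeta^2|\nabla^{i+1}u|^2+C_\eta r^{-2i}E_i(s).
\eeq

{\it Step 3.} The tensor $V=\nabla^iu$ is harmonic in each phase. Integrating by parts and denoting the jump by $[\,\cdot\,]$, we get
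\beq\label{step3}
\int\sigma\zeta^2|\nabla V|^2\le C\int\sigma|\nabla\zeta|^2|V|^2+2\sum_j\Big|\int_{\Gamma_j}\zeta^2[\sigma V\cdot\p_\nu V]\,dS\Big|.
\eeq
On either side of $\Gamma_j$ put $\phi=u$ and $\psi=\p_\nu u$. Using $\Delta u=0$ to eliminate higher normal derivatives, we can write
$$V=A\phi+B\psi,\qquad\p_\nu V=A'\phi+B'\psi.$$
Here $A,B,A',B'$ are tangential differential operators of orders $i,i-1,i+1,i$ with smooth tensor coefficients. They are the same on both sides, and $A,A'$ annihilate constants. As $\phi$ and $\sigma\psi$ do not jump, the terms containing both $\phi$ and $\psi$ cancel in $[\sigma V\cdot\p_\nu V]$.

The principal parts of the four operators are those for the tangent hyperplane. Hence, in an orthonormal frame containing $\nu$, the principal parts of $A$ and $B'$ have only components with an even number of normal indices, and those of $B$ and $A'$ have only components with an odd number. So the products of principal parts in $A\phi\cdot A'\phi$ and $B\psi\cdot B'\psi$ vanish. In what remains, a derivative of $\phi$ of order $i+1$ is multiplied only by one of order at most $i-1$, and a derivative of $\psi$ of order $i$ only by one of order at most $i-2$. We integrate these terms by parts once on $\Gamma_j$. The last sum in \eqref{step3} is then at most
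$$C\int\zeta^2(M_i^2+N_i^2)\,dx'+Cr^{-2}\sum_{l=1}^{i-1}\int_{\mathrm{supp}\,\zeta}(M_l^2+N_l^2)\,dx'.$$
Apply \eqref{step2} with a small $\eta$ to the first term, and with a slightly larger cutoff to the others. This fixes $R_1$ and yields $E_{i+1}(s)\le CE_i(s')$ whenever $s'-s\ge r/C$.

{\it Step 4.} Iterating and using \eqref{step2} again, we obtain
$$\int_{|x'-y'|<r/2}M_i^2\,dx'\le Cr^{-2i}E_1(r),\qquad i\le m+n.$$
The point $y$ lies on one of the uniformly smooth graphs $x_1=-f_1+t\delta$, $0\le t\le1$. Sobolev's inequality on this graph gives $|\nabla^mu^+(y)|^2\le Cr^{-d-2m}E_1(r)$. Since $\rho(y)\le Cr$, this is the assertion.

If $|y|+\sqrt\ep>R_1$, then a ball of fixed radius about $y$ meets at most one interface. In this ball we repeat Step 3, using the ordinary trace inequality on each side in place of \eqref{step2}, and apply Sobolev's inequality.\qed

\subsection{First consequences}
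\begin{lemma}\label{lem:osc}
If $k_1,k_2\le1$, $x\in B_{R_*}$, and $u$ is a solution in $B=B_{\rho(x)/4}(x)$, then $|\nabla^mu(x)|\le C\rho(x)^{-m}\osc_Bu$.
\end{lemma}
\pf We have $|\Om\cap B|\le C\rho^{n+1}$, and $k_j\le2\ell$ by \eqref{tau}. Hence $\int_B\sigma\le C\rho^{n+1}$. By Caccioppoli's inequality, the energy $\int\sigma|\nabla u|^2$ on any smaller concentric ball is at most $C\rho^{n-1}(\osc_Bu)^2$. Lemma \ref{lem:core} gives the estimate for $u^+$ at the points of $B_{\rho/8}(x)$, and then \eqref{dir} gives it for $u^-$.\qed

\begin{prop}\label{prop:easy}
Theorem \ref{thm2} holds if $\ell\ge\ell_0$, and in particular if $\tau\le0$. It also holds if $n=2$, and then $(1+k_j)|\nabla^mu|\le C\rho^{-m}$ in $D_j$.
\end{prop}
\pf If $\ell\ge\ell_0$, Lemmas \ref{lem:basic} and \ref{lem:core} bound all derivatives of $u^+$. We then apply \eqref{dir} to $u^-$ and \eqref{neu2} to $k_ju^-$.

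Let $n=2$. If $k_1,k_2\le1$, use Lemmas \ref{lem:basic} and \ref{lem:osc}. If $k_1,k_2\ge1$, apply that case to the stream function $v$ defined by $\nabla v=\sigma(-\p_2u,\p_1u)$. It solves \eqref{eq} with $1/k_j$ and $\tilde H$, and $\tau$ is unchanged.\qed

From now on we assume $\ell\le\ell_0$.

\subsection{Touching conductors}
Let $h$ be the bounded harmonic function in $\Om^0$ which equals $0$ on $\p D_1^0\setminus\{0\}$ and $1$ on $\p D_2^0\setminus\{0\}$, and has no net flux at infinity. Both $u^0$ and $h$ are obtained by solving exterior Dirichlet problems and, if $n\ge3$, removing the net flux with the capacitary potential. They are unique: since a point is polar, a bounded harmonic function which is constant on $\p\Om^0\setminus\{0\}$ and has no net flux is constant.

Since $h(\infty)$ is the mean of $h$ on large spheres, the maximum principle gives $0<h<1$. The cusp has width comparable to $|x'|^2$, so $|\nabla h|\le C|x|^{-2}$ there. The function $u^0-u^0|_{\p\Om^0}$ vanishes on both walls of the cusp. Its maximum on a cross-section is therefore at most half of its maximum within distance $C|x'|^2$. Hence it is $O(e^{-1/(C|x|)})$, and so is its gradient; see also \cite{KLeeY}. Thus $\Fcal$ is well defined. For $n\ge3$ put
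\beq\label{C}
\mathcal C=\int_{S^1}\frac{dS}{a}\quad(n=3),\qquad\mathcal C=-\int_{\p D_2^0}\p_\nu h\,dS\quad(n\ge4).
\eeq

\begin{lemma}\label{lem:touch}
{\rm(a)} $\Fcal(x_1)>0$.

\noindent{\rm(b)} Suppose that $\ell\to0$, that $u-C_j\to0$ on $\Gamma_j$ away from the origin for some constants $C_j$, and that $C_2-C_1\to w_*$. Then $u^+\to u^0+w_*(h-h(\infty))$ away from the origin, with all derivatives and up to the boundary.
\end{lemma}
\pf (a) Apply Green's formula to $h$ and $u^0-u^0|_{\p\Om^0}-x_1$. The contributions of the cusp and of infinity vanish, so $\Fcal(x_1)=-\int_{\p\Om^0}x_1\p_\nu h\,dS$. This is positive by Hopf's lemma, since $(-1)^jx_1>0$ on $\p D_j^0$ away from the origin.

(b) Lemmas \ref{lem:basic} and \ref{lem:core} give compactness, and the uniqueness statement above identifies the limit.\qed

Let $\Gamma_2^R$ be the part of $\Gamma_2$ in the neck with $|x'|<R$. Since the total flux through $\Gamma_2$ vanishes,
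\beq\label{flux}
\int_{\Gamma_2^R}(\p_1u^+-\nabla f_2\cdot\nabla'u^+)\,dx'=\int_{\Gamma_2\setminus\Gamma_2^R}\p_\nu u^+dS.
\eeq

\section{Expansion of $u$ in two dimensions}
\subsection{Reflection identities}
Let $v$ be the stream function. Then $F=u+iv$ is holomorphic in $\Om$, and we may assume $F-\Hcal=O(1/z)$. The function $G_j=\frac{1+k_j}2(u+iv/k_j)$ is holomorphic in $D_j$, and $F=G_j-\tau_j\overline{G_j}$ on $\Gamma_j$. Denote the Cauchy integral
$$\frac{\tau_j}{2\pi i}\int_{\Gamma_j}\frac{\overline{G_j(z')}}{z'-z}\,dz'$$
by $S_j$ in $D_j$ and by $F_j$ outside $D_j$. The jump relation $S_j-F_j=\tau_j\overline{G_j}$ and Liouville's theorem give
\beq\label{rep}
\begin{gathered}
F=\Hcal+F_1+F_2\ \mbox{ in }\Om,\\
G_1=\Hcal+S_1+F_2\ \mbox{ in }D_1,\qquad G_2=\Hcal+S_2+F_1\ \mbox{ in }D_2.
\end{gathered}
\eeq
Consequently,
\beq\label{refl}
F_1+\tau_1\overline{F_2}=s_1\ \mbox{ on }\Gamma_1,\qquad F_2+\tau_2\overline{F_1}=s_2\ \mbox{ on }\Gamma_2,
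\eeq
where $s_j=S_j-\tau_j\overline{(\Hcal+S_j)}$.

\begin{lemma}\label{lem:FS}
For $m\ge1$ we have $|S_j^{(m)}|\le C$ in $D_j$ and $|F_j^{(m)}|\le C\rho^{-m}$ outside $D_j$.
\end{lemma}
\pf Proposition \ref{prop:easy} gives $|G_j^{(m)}|\le C\rho^{-m}$. In particular $G_j$ is bounded in $L^1(\Gamma_j)$ modulo constants. The Plemelj formulas for $\overline{G_j}$ and $G_j$ show that
$$S_j(z)=\frac{\tau_j}\pi\int_{\Gamma_j}\overline{G_j(z')}\,d_{z'}\arg(z'-z),\qquad z\in\Gamma_j.$$
The kernel is smooth, and constants are mapped to constants. This proves the first estimate. The second one holds on $\Gamma_j$ by the jump relation. Outside $D_j$ we have $|z-(-1)^j\ell|\approx\rho(z)$, and we apply the maximum principle to $(z-(-1)^j\ell)^mF_j^{(m)}$.\qed

With $\pm$ the common sign of $\tau_1$ and $\tau_2$, define
\beq\label{c}
c=\frac{b\pm\bar b}{\kappa},\qquad b=\Hcal'(0)+S_1'(-\ep/2)+S_2'(\ep/2).
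\eeq
For disks the kernel above is constant, so $b=\Hcal'(0)$.

\begin{lemma}\label{lem:ode}
The function $g=F_2'$ satisfies
\beq\label{ode}
(1-\tau)g+\kappa\big((p^2-z^2)g\big)'=\kappa c+e(z),\qquad|e|\le C\rho,\qquad\mbox{for }\Re z\le0.
\eeq
On the imaginary axis, $F_1'=\tau_1\overline{F_2'}+O(1)$.
\end{lemma}
\pf For $|t|\le R_0$ put $\phi_j(t)=F_j(it)$, and regard $s_j$ as a function of $t$ on the graph $z=it+(-1)^jf_j(t)$. For $f=-f_1$ or $f=f_2$, we have $f=O(\rho^2)$ and $f'=O(\rho)$. Taylor's formula and Lemma \ref{lem:FS} give
$$\tfrac d{dt}F_j(it+f)=\phi_j'-i(f\phi_j')'+O(\rho),\qquad\tfrac{d^2}{dt^2}F_j(it+f)=\phi_j''+O(\rho^{-1}),$$
and $(f\phi_j')'=O(1)$. So the first identity in \eqref{refl} implies
$$\phi_1'+\tau_1\bar\phi_2'=O(1),\qquad\phi_1''+\tau_1\bar\phi_2''=O(\rho^{-1}).$$
This proves the last claim, which is trivial for $|t|>R_0$. It also gives $(f\phi_1')'=-\tau_1(f\bar\phi_2')'+O(\rho)$. With $\psi=\phi_2'$, the derivatives of the two identities \eqref{refl} now read
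\begin{align*}
\bar\phi_1'&=-\tau_1\psi-2i\tau_1(f_1\psi)'+\bar s_1'(0)+O(\rho),\\
\psi&=-\tau_2\bar\phi_1'+i(1+\tau)(f_2\psi)'+s_2'(0)+O(\rho).
\end{align*}
Eliminating $\phi_1'$ and using $1-|\tau_j|\le1-\tau\le\ell$, we obtain
$$(1-\tau)\psi-2i(\delta\psi)'=s_2'(0)-\tau_2\bar s_1'(0)+O(\rho)=i\kappa c+O(\rho).$$
The last equality follows from $s_j'(0)=iS_j'+i\tau_j\overline{(\Hcal'+S_j')}$, evaluated at $(-1)^j\ep/2$.

We may replace $2\delta$ by $2\ep+\kappa t^2=\kappa(p^2-z^2)$ with an error $O(\rho)$. As $\psi(t)=ig(it)$, this is \eqref{ode} for $z=it$, $|t|\le R_0$. By convexity and Lemma \ref{lem:FS}, $e$ is holomorphic and bounded by $C$ in the left half-plane. Hence $|e|\le C\rho$ on the whole imaginary axis, and the maximum principle for $e/(z-\ell)$ finishes the proof.\qed

\subsection{The singular term}
The substitution $t=(1-ps)/(1+ps)$ in the definition of $L$ gives
\beq\label{qprime}
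q'(z)=\int_0^{1/p}\frac{\varpi(s)\,ds}{(1-sz)^2},\qquad\varpi(s)=\Big(\frac{1-ps}{1+ps}\Big)^\beta.
\eeq
We have $2\beta p=(1-\tau)/\kappa$ and $\varpi\le e^{-2\beta ps}$, while $\varpi\ge e^{-4\beta ps}$ for $s\le1/(2p)$. Therefore
\beq\label{q0}
q'(0)=\int_0^{1/p}\varpi\,ds\approx1/\ell.
\eeq
If $\Re z\le0$ or $z\in\Om\cap B_{R_0}$, then $|1-sz|\ge(1+s|z|)/C$ for $0\le s\le1/p$. Indeed, in the second case either $s|z|\le1/2$, or $|z|\ge p/2$ and $|\Re z|\le C|z|^2\le|z|/2$. For such $z$ it follows that $|q'|\le C/\rho$ and $|q''|\le C/\rho^2$.

\begin{prop}\label{prop:2d}
In each phase of $B_{R_0}$, $\p_1u-i\p_2u=c\Psi'+O(1)$.
\end{prop}
\pf Let $\Re z\le0$ and $Z=(z-p^2s)/(1-sz)$ for $0\le s\le1/p$. Then $\Re Z\le0$ and $\p_zZ=(1-p^2s^2)/(1-sz)^2$. Direct differentiation and \eqref{ode} give
$$\frac{d}{ds}\big(\varpi(s)\,g(Z)\,\p_zZ\big)=-\frac{\varpi(s)}{(1-sz)^2}\Big(c+\frac{e(Z)}\kappa\Big).$$
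We integrate over $[0,1/p]$. Since $\rho(Z)\le C\ell+C|z|/(1+s|z|)$,
$$|g(z)-cq'(z)|\le C\ell\int_0^{1/p}\varpi\,ds+C\int_0^\infty\frac{|z|\,ds}{(1+s|z|)^3}\le C.$$
On the imaginary axis $\overline{q'(z)}=q'(-z)$. Also $\tau_1\bar c=c+O(\ell)$. So Lemma \ref{lem:ode} gives $F_1'(z)=cq'(-z)+O(1)$ on this axis, and then for $\Re z\ge0$ by the maximum principle. Both expansions extend across the neck, because it has width $O(\rho^2)$ and all the second derivatives are $O(\rho^{-2})$. It remains to use \eqref{rep}, with $u=\Re F$ in $\Om$ and $u=(1-\tau_j)\Re G_j$ in $D_j$.\qed

\begin{prop}\label{prop:c}
The number $c$ has the limits stated in Theorem \ref{thm1}.
\end{prop}
\pf Let $k_1,k_2>1$ and $\ell\to0$. Then $\varpi\to1$ pointwise, so for fixed $R$
$$\int_{-R}^Rq'(it)\,dt=\int_0^{1/p}\frac{2R\,\varpi(s)}{1+s^2R^2}\,ds\to\pi.$$
Hence the left-hand side of \eqref{flux} is $2\pi c+O(R)+o(1)$. By Proposition \ref{prop:easy}, $\osc_{D_j}u\le C\ell\log(1/\ell)$, and $u$ varies by at most $C\ep/\ell$ on the shortest segment between the inclusions. So Lemma \ref{lem:touch}(b) applies with $w_*=0$. Letting $\ell\to0$ and then $R\to0$ in \eqref{flux}, we get $2\pi c\to\Fcal(H)$. If $k_1,k_2<1$, the same argument applies to the stream function $v$, which equals $\Re\{-iF\}$ in $\Om$.\qed

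\section{Asymptotic Estimates for $\nabla u$ in higher dimensions}
Throughout this section $n\ge3$.

\subsection{Highly conducting inclusions}
Let $k_1,k_2>1$ and $\gamma=1/k_1+1/k_2\le2\ell$. Put $\Lambda=\log(2\rho/\ell)$ if $n=3$ and $\Lambda=1$ if $n\ge4$. We apply \eqref{neu0}--\eqref{neu2} to $v=k_ju^-$, for which $\p_\nu v=\p_\nu u^+$. Integration shows that
\beq\label{T}
|\nabla u^+|\le A\rho^{-2}+A'\rho^{-1}\ \mbox{on }\Gamma_j\quad\Longrightarrow\quad T\le C(A\Lambda\rho^{-2}+A'\rho^{-1}).
\eeq
Testing the equation with a cutoff function times $u-u(0)$, we also have
\beq\label{cacc}
\int_{B_r}\sigma|\nabla u|^2\le\frac Cr\,\osc_{B_{2r}}u\int_{B_{2r}}\sigma|\nabla u|.
\eeq
Let $C_j$ be the mean of $u$ on $\Gamma_j$, and let $w_\infty=C_2-C_1$.

\begin{lemma}\label{lem:crude}
We have $|\nabla^mu^+|\le C\rho^{-m-1}$ in $\Om\cap B_{2R_*}$. In $D_j$,
$$k_j|\nabla^mu|\le C\Lambda\rho^{-m-1},\qquad k_j|u-C_j|\le C\Lambda/\rho.$$
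\end{lemma}
\pf For $n=3$ the first estimate follows from Lemmas \ref{lem:basic} and \ref{lem:core}. For $n\ge4$ put $A=\sup_{\Om\cap B_{2R_*}}\rho^2|\nabla u|$, which is finite. By \eqref{T} and \eqref{neu1}, $\int_{B_{2r}}\sigma|\nabla u|\le CAr^{n-2}$ for $\ell\le r\le R_*$. So \eqref{cacc} gives $\int_{B_r}\sigma|\nabla u|^2\le CAr^{n-3}$. Lemmas \ref{lem:basic} and \ref{lem:core} now yield $\rho^{2m+2}|\nabla^mu^+|^2\le C(A+1)$. The case $m=1$ shows that $A\le C$. The estimates in $D_j$ follow from \eqref{neu2} and \eqref{neu0}.\qed

Let $w(x')=u(f_2,x')-u(-f_1,x')$, and let $M_i$ be as in the proof of Lemma \ref{lem:core}. By Lemma \ref{lem:crude}, the tangential gradient of $u$ on $\Gamma_j$ is $O(\gamma\Lambda\rho^{-2})$. Hence, in the neck,
\beq\label{gap}
|\p_1u-w/\delta|\le\delta M_2,\qquad|\nabla'u|\le C(\gamma\Lambda\rho^{-2}+\rho M_1+\delta M_2).
\eeq

\begin{prop}\label{prop:high}
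Theorem \ref{thm2} holds for $k_1,k_2>1$ and $n\ge3$.
\end{prop}
\pf For $n\ge4$ this is Lemma \ref{lem:crude}. Let $n=3$. Note that $\delta\approx\rho^2$ in the neck where $|x'|\ge\ell$.

The right-hand side of \eqref{flux} with $R=R_0$ is bounded. On the left, the disk $|x'|<\ell$ contributes $O(1)$. Outside this disk, by Lemma \ref{lem:crude} and \eqref{gap}, the integrand is
$$w_\infty/\delta+O(\gamma\Lambda\rho^{-3}+\rho^{-1}).$$
The error has a bounded integral, and $\int_{\ell<|x'|<R_0}\delta^{-1}dx'\approx1/\theta$. Therefore $|w_\infty|\le C\theta$.

Where $\rho\ge\sqrt\ell/2$, Lemma \ref{lem:crude} now gives $|u-C_1|\le C\theta$ in both inclusions. In the neck, $u$ differs from a convex combination of its values at the two ends of the segment by at most $\delta^2M_2\le C\rho$. The maximum principle in $B_{\sqrt\ell}$ thus gives
\beq\label{oscth}
\osc_{B_{\sqrt\ell}}u\le C\theta,\qquad\mbox{and hence }|w|\le C\theta\ \mbox{ for all }|x'|\le R_0.
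\eeq

We prove by induction on $s=0,1,2,\dots$ that
\beq\label{boot}
|\nabla^mu^+|\le C(\theta+\rho^s)\rho^{-m-1}\quad\mbox{for all }m\ge1.
\eeq
The case $s=0$ is known. Assume \eqref{boot} for some $s$. By \eqref{gap} and \eqref{oscth}, it holds for $s+1$ and $m=1$ except possibly in the part of the neck where $|x'|\le\ell$. Let $A$ be the supremum of $\ell^2|\nabla u^+|$ over that part. Then $|\nabla u^+|\le C(A+\theta+\rho)\rho^{-2}$ everywhere in $\Om\cap B_{2R_*}$. By \eqref{T} and \eqref{neu1},
$$\int_{B_{8\ell}}\sigma|\nabla u|\le C(A+\theta)\ell.$$
From \eqref{cacc}, \eqref{oscth} and Lemma \ref{lem:core} we get $A^2\le C\theta(A+\theta)$, so $A\le C\theta$. This proves \eqref{boot} for $s+1$ and $m=1$. Using \eqref{T} and \eqref{neu1} once more, we find
$$\int_{B_{\rho(y)/4}(y)}\sigma|\nabla u|^2\le C(\theta+\rho^{s+1})^2+C\gamma(\theta\Lambda+\rho)^2/\rho\le C(\theta+\rho^{s+1})^2.$$
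Lemma \ref{lem:core} completes the induction.

The choice $s=m+1$ gives the estimate in $\Om$. The choice $s=1$ and \eqref{neu2} give $k_j|\nabla^mu|\le C(\theta\Lambda+\rho)\rho^{-m-1}$ in $D_j$, which implies both estimates there.\qed

\subsection{The profile for highly conducting inclusions}\label{sub:highprofile}
We prove Theorem \ref{thm3}(i). By Proposition \ref{prop:high} and \eqref{neu0},
\beq\label{uC}
k_j|u-C_j|\le C(\theta\Lambda/\rho+1)\quad\mbox{in }D_j.
\eeq
We first show that $w_\infty/\theta\to\Fcal(H)/\mathcal C$. If $n\ge4$, then $\rho^{-2}$ is uniformly integrable on $\Gamma_2$. By Lemma \ref{lem:touch}(b), the identity $\int_{\Gamma_2}\p_\nu u^+=0$ passes to the limit and gives $\Fcal(H)=\mathcal Cw_*$ for every limit point $w_*$ of $w_\infty$. If $n=3$, then $w_*=0$. We repeat the computation of \eqref{flux} with \eqref{uC} and Proposition \ref{prop:high}, and obtain
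$$w_\infty\int_{\ell<|x'|<R}\frac{dx'}\delta=\int_{\Gamma_2\setminus\Gamma_2^R}\p_\nu u^+dS+O(R+\theta).$$
For fixed $R$, the integral on the left is $(\mathcal C+o(1))/\theta$. It remains to let $\ell\to0$ and then $R\to0$.

Next, consider
$$\ell^2\theta^{-1}\p_1u(0,\ell y')\qquad\mbox{and}\qquad k_j\ell\theta^{-1}\big(u(\ell y)-C_j\big),\quad\ell y\in D_j.$$
Along a subsequence they converge locally smoothly to functions $P(y')$ and $U_j(y)$, and $|P|\le C(1+|y'|)^{-2}$. The function $U_j$ is harmonic in $\{(-1)^jy_1>0\}$, vanishes at infinity by \eqref{uC}, and satisfies $\p_1U_j=P$ on $\{y_1=0\}$. Thus $U_1=-U_2=(-\Delta)^{-1/2}P$ on this hyperplane. By \eqref{tau}, $\gamma/\ell\to(1-t)/2$. We divide the identity
$$w=w_\infty+(u-C_2)|_{\Gamma_2}-(u-C_1)|_{\Gamma_1}$$
by $\theta$ and use \eqref{gap}. In the limit,
$$(t^2+a)P+\tfrac{1-t}2(-\Delta)^{-1/2}P=\Fcal(H)/\mathcal C.$$
Since $\Fcal(x_1)\ne0$, this proves in particular that \eqref{P} has a solution.

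For uniqueness, let $P$ solve the homogeneous equation. The case $t=1$ is trivial. If $t<1$, the harmonic extension $W$ of $(-\Delta)^{-1/2}P$ to $\{y_1>0\}$ vanishes at infinity and satisfies $(t^2+a)\p_1W=\frac{1-t}2W$ on the boundary. So it has no positive maximum and no negative minimum, and $P=0$.

The expansion follows in $\Om\cap B_{K\ell}$ for each fixed $K$, by \eqref{gap}. Outside $B_{K\ell}$, both $\ell^2\theta^{-1}|\nabla u|$ and $|P_t(x'/\ell)|$ are at most $CK^{-2}+o(1)$. This proves Theorem \ref{thm3}(i).\qed

\subsection{Almost insulating inclusions}
Let $k_1,k_2<1$, so that $k_1+k_2\le2\ell$. As in \cite{DLY,DLY2}, we reduce the problem to an equation in $x'$. Here that equation has an additional nonlocal term. Put
$$U(x')=u(0,x'),\qquad\omega(r)=\osc_{B_r}u.$$
Let $\ell\le r\le R_0$ and $|x'|\le r$. By Lemma \ref{lem:osc}, $|\nabla^mu|\le C\rho^{-m}\omega(2r)$ on the segment over $x'$, including the limits from the inclusions. Integrate $\Delta u=0$ over this segment, use the flux conditions at its ends, and apply Taylor's formula in $x_1$. This gives
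\beq\label{red}
\nabla'\cdot\big((\ep+a)\nabla'U\big)+k_2\p_1u^-|_{\Gamma_2}-k_1\p_1u^-|_{\Gamma_1}=O\big(\rho\,\omega(2r)\big).
\eeq
In particular, $|\nabla'\cdot(a\nabla'U)|\le C(\rho+\ell/\rho)\,\omega(2r)$.

Write $U(r)$ for the function $\xi\mapsto U(r\xi)$ on $S^{d-1}$, and define $\Mcal\ge0$ by $\Mcal(\Mcal+d)=\mathcal A$. The first two eigenvalues of $\Mcal$ are $0$ and $\alpha$. In polar coordinates,
$$\nabla'\cdot(a\nabla'U)=a(\xi)\,(r\p_r+\Mcal+d)(r\p_r-\Mcal)U.$$
We invert the first factor, starting from $r=0$. Since $\Mcal\ge0$ and $d\ge2$,
\beq\label{Z}
\|r\p_rU-\Mcal U\|\le Cr^{-d}\omega(2r)\int_0^rs^{d-1}\Big(s+\ell+\frac\ell s\Big)ds\le C\Big(r+\frac\ell r\Big)\omega(2r).
\eeq

\begin{prop}\label{prop:low}
There is $R_2>0$ such that, if $u$ is any solution in $B_R$ with $R\le R_2$, then
$$\omega(r)\le C(r/R)^\alpha\omega(R)\qquad\mbox{for }\ell\le r\le R.$$
Consequently, Theorem \ref{thm2} holds for $k_1,k_2<1$ and $n\ge3$.
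\end{prop}
\pf Let $K$ be a large constant and let $L>0$ satisfy $K^2\ell\le L\le R/2$. Put
$$N=\sup_{L\le r\le R}r^{-\alpha}\omega(r),\qquad A=R^{-\alpha}\omega(R).$$
We show that $N\le CA$. The choice $L=K^2\ell$ then proves the estimate, which is trivial if $K^2\ell>R/2$.

Let $Z=r\p_rU-\Mcal U$ and $L/K\le r\le R/2$. We have $\omega(2s)\le CN(s+L)^\alpha$ for $s\le R/2$, and
\beq\label{duh}
U(r)=(2r/R)^{\Mcal}U(R/2)-\int_r^{R/2}(r/s)^{\Mcal}Z(s)\,\frac{ds}s.
\eeq
We use \eqref{duh} for the part of $U(r)$ orthogonal to constants, on which $\Mcal\ge\alpha$. For the weighted mean of $U(r)$, we integrate the mean of $Z(s)/s$ from $L/K$ to $r$ instead. If $c_*$ is the weighted mean of $U(L/K)$, then \eqref{Z} gives
$$\|U(r)-c_*\|\le C(r+L)^\alpha\big(A+(R+K^{-1})N\big).$$
By Lemma \ref{lem:osc}, $|\nabla_SU(r)|\le CN(r+L)^\alpha$, and $|u-U|\le CRN(r+L)^\alpha$ across the neck. Let $\eta>0$. If $R_2+K^{-1}$ is small in terms of $\eta$, interpolation on the sphere yields
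\beq\label{neckbd}
|u-c_*|\le(\eta N+C_\eta A)(|x'|+L)^\alpha\quad\mbox{in the neck, for }L/K\le|x'|\le R/2.
\eeq

Let $\Theta$ be the Poisson integral of $|x'|^\alpha$ in $\{x_1<0\}$. Since $0<\alpha<1$, we have $\Theta\approx|x|^\alpha$. We claim that in $D_1\cap B_{R/2}$,
$$|u-c_*|\le C(\eta N+C_\eta A)\,\Theta(x-Le_1)+CNL^\alpha\,|Kx/L-e_1|^{2-n}.$$
The right-hand side is harmonic there, so it suffices to check the boundary. On $\p B_{R/2}$ we use $|u-c_*|\le\omega(R)$. On $\Gamma_1$ we use \eqref{neckbd} if $|x'|\ge L/K$, and $|u-c_*|\le\omega(L)\le NL^\alpha$ otherwise. The reflected bound holds in $D_2$.

For $L\le r\le R/2$, these bounds and \eqref{neckbd} control $u$ on all of $\p B_r$. By the maximum principle,
$$\omega(r)\le Cr^\alpha(\eta N+K^{-1}N+C_\eta A).$$
Choosing $\eta$, and then $K$ and $R_2$, we get $N\le N/2+CA$. The last assertion follows from Lemmas \ref{lem:basic} and \ref{lem:osc}.\qed

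Put $b(r)=r^{-\alpha}\Pi U(r)$. Then $rb'=r^{-\alpha}\Pi Z$, so
\beq\label{b}
\|b(r)-b(s)\|\le C(s+\ell/r)R^{-\alpha}\omega(R),\qquad\ell\le r\le s\le R/2.
\eeq

\subsection{The profile for almost insulating inclusions}\label{sub:lowprofile}
Consider bounded harmonic functions in $\Om^0$, or in its part near the origin, with zero Neumann data on $\p\Om^0\setminus\{0\}$. Since $|\Om^0\cap B_r|\le Cr^{n+1}$, a cutoff argument shows that they are weak solutions of finite energy. Conversely, finite energy solutions are bounded near $0$ by the maximum principle. In particular $v^0$ is unique. By Lemma \ref{lem:basic} and Proposition \ref{prop:low}, it exists and is the smooth limit of $u^+$ away from the origin as $\ell\to0$.

Lemmas \ref{lem:core} and \ref{lem:osc}, Proposition \ref{prop:low} and \eqref{b} hold for such solutions with $\ell=0$. The proofs are the same, with all terms from the interior of the inclusions omitted: only the first alternative occurs in Step 1 of Lemma \ref{lem:core}, and $L>0$ is arbitrary in Proposition \ref{prop:low}. Thus every local solution $v$ has a limit $b_v(0)=\lim_{r\to0}b_v(r)$, and $\Bcal(H)=b_{v^0}(0)$ is well defined.

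\begin{lemma}\label{lem:onto}
The map $\Bcal$ takes the harmonic polynomials onto $\Ycal$.
\end{lemma}
\pf Fix $Y\in\Ycal$ with $\|Y\|=1$. It suffices to find a harmonic polynomial $H$ with $\langle\Bcal(H),Y\rangle\ne0$. Let $\Om_R$ be the part of the neck of $\Om^0$ where $|x'|<R$, and let $\mathcal S$ be the space of finite energy solutions in $\Om_R$ with zero Neumann data on the two walls. By Lemma \ref{lem:core}, the maximum principle and \eqref{b}, the functional $J(v)=\langle b_v(0),Y\rangle$ is bounded on $\mathcal S$ by a multiple of $\|\nabla v\|_{L^2}$.

We first show that $J\ne0$ if $R$ is small. The function $v_*=|x'|^\alpha Y(x'/|x'|)$ solves $\nabla'\cdot(a\nabla'v_*)=0$. Let $v\in\mathcal S$ equal $v_*$ on $|x'|=R$, so that $|v|\le CR^\alpha$. Let $\phi=v-v_*$, and let $\bar\phi(x')$ be its mean in $x_1$. We have
$$\int\nabla'\phi\,dx_1=\delta\nabla'\bar\phi+O\Big(R\int|\p_1\phi|\,dx_1\Big),\qquad|\delta-a|\le CR\delta,$$
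and $\int a\nabla'v_*\cdot\nabla'\bar\phi\,dx'=0$. Hence
$$\|\nabla\phi\|_{L^2}^2=-\int_{\Om_R}\nabla'v_*\cdot\nabla'\phi\le CR\,\|\nabla v_*\|_{L^2}\|\nabla\phi\|_{L^2},$$
so $\|\nabla\phi\|_{L^2}\le CR^{1+\alpha+d/2}$. Integrating radially from $|x'|=R$, we get $\|\bar\phi(R/4)\|\le CR^{1+\alpha}$. With Lemma \ref{lem:osc} this gives $b_v(R/4)=Y+O(R)$, and then $J(v)=1+O(R)$ by \eqref{b}. Fix $R$ so that $J\ne0$.

We finish with the duality proof of the Runge property \cite{Lax}. Write $J(v)=\int_{\Om_R}X\cdot\nabla v$ with $X\in L^2$. Let $\Phi$ be the finite energy function satisfying
$$\int_{\Om^0}\nabla\Phi\cdot\nabla\phi=\int_{\Om_R}X\cdot\nabla\phi\quad\mbox{whenever }\nabla\phi\in L^2(\Om^0).$$
It is harmonic outside $\Om_R$, and we normalize it to vanish at infinity. Take for $\phi$ the product of $v^0$ and a cutoff function equal to $1$ on $B_{2R_*}$. Green's formula gives
$$J(v^0)=\int_{\p B_{2R_*}}(\Phi\,\p_rv^0-v^0\p_r\Phi)\,dS=\int_{\p B_{2R_*}}(\Phi\,\p_rH-H\p_r\Phi)\,dS.$$
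If this vanished for all harmonic polynomials, then $\Phi$ would vanish outside $B_{2R_*}$, and hence in the connected set $\Om^0\setminus\overline{\Om_R}$. Extending any $v\in\mathcal S$ across $|x'|=R$, we would get $J(v)=\int_{\Om_R}\nabla\Phi\cdot\nabla v=0$, since $\Phi=0$ on $|x'|=R$. This is a contradiction.\qed

We now prove Theorem \ref{thm3}(ii). By Proposition \ref{prop:low}, along a subsequence $\ell^{-\alpha}(u(\ell y)-u(0))$ converges locally smoothly in each inclusion, and on $\{y_1=0\}$, to a function $V$ with
$$|\nabla^mV|\le C(1+|y|)^{\alpha-m},\qquad m\ge0.$$
Since $u$ varies by $O(\rho^{1+\alpha})$ across the neck, $V$ is continuous across $\{y_1=0\}$. It is harmonic on both sides and grows sublinearly, so it is the Poisson integral of its trace. As $(k_1+k_2)/\ell\to(1-t)/2$, the limit of \eqref{red} is the equation in \eqref{V}.

In \eqref{b}, replace $r$ by $\ell r$, let $\ell\to0$ and then $s\to0$. Together with the limit of \eqref{Z}, this gives
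$$\|\Pi V(r)-r^\alpha\Bcal(H)\|+\|r\p_rV-\Mcal V\|\le Cr^{\alpha-1},\qquad r\ge1.$$
Hence the weighted mean of $V(r)$ converges to a constant $V_\infty$ at the rate $r^{\alpha-1}$. On the eigenspaces where $\Mcal>\alpha$, we use \eqref{duh} with the upper limit tending to infinity, and find that this part of $V(r)$ is $O(r^{\alpha-1})$. So
$$\|V(r)-r^\alpha\Bcal(H)-V_\infty\|\le Cr^{\alpha-1}.$$
All angular derivatives of this difference are $O(r^\alpha)$. By interpolation it tends to $0$ uniformly, and $V$ solves \eqref{V}.

The difference $W$ of two solutions of \eqref{V} may be assumed to vanish at infinity. At a positive maximum, $\nabla\cdot((t^2+a)\nabla W)\le0$ and $(-\Delta)^{1/2}W>0$. Hence $W=0$ if $t<1$. For $t=1$ this follows from the usual maximum principle.

Finally, the flux condition gives $|\p_1u^+|\le C\rho^\alpha$ in the neck. So the expansion holds in $B_{K\ell}$ for each fixed $K$. Outside $B_{K\ell}$ both of its sides are at most $C(K\ell)^{\alpha-1}$. This proves Theorem \ref{thm3}(ii).\qed

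\section{Boundary Value Problem}
Let $\mathcal O$ be a bounded domain containing $\overline{D_1^0\cup D_2^0}$, and let $\ep$ be small.

\begin{theorem}
Let $u$ solve $\nabla\cdot\sigma\nabla u=0$ in $\mathcal O$ with $\osc_{\mathcal O}u\le1$. Then the estimates of Theorem \ref{thm2} hold on compact subsets of $\mathcal O$. If $n=2$ and $\ell\le\ell_0$, the decomposition $u=\Re\{c\Psi\}+u_b$ of Theorem \ref{thm1} holds in $B_{R_0}$.
\end{theorem}
\pf The proofs of these statements use the condition at infinity only in Lemma \ref{lem:basic} and in \eqref{rep}. Caccioppoli's inequality, with a cutoff function equal to $1$ near the inclusions, bounds the energy on compact subsets of $\mathcal O$. This replaces Lemma \ref{lem:basic}; we take $\mu$ small in Lemma \ref{lem:core} so that all balls lie in $\mathcal O$. If $n=2$, fix a curve in $\mathcal O$ which closely surrounds both inclusions. The stream function is defined inside it and has bounded oscillation there, by interior estimates and the maximum principle. Then \eqref{rep} holds with $\Hcal$ equal to the Cauchy integral of $F$ over this curve, and the derivatives of $\Hcal$ are bounded near the inclusions.\qed

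\end{document}
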